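# Self-similar blow-up for the fractional Korteweg–de Vries equation in the whole energy-supercritical range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fractional Korteweg–de Vries equation
$$\partial_tu-\partial_x(|D|^\alpha u-u^2)=0$$
has smooth, compactly supported initial data that blow up in finite time, for every $\alpha\in(0,\frac13)$. This is the whole energy-supercritical range, in which blow-up was conjectured by Linares, Pilod and Saut and by Klein and Saut. The amplitude of the solutions grows like $(T-t)^{-\alpha/(1+\alpha)}$. More precisely, we construct infinitely many smooth self-similar profiles and show that each is stable up to finitely many directions.

The profiles are obtained by desingularizing the steady state $A|x|^{-\alpha}$. The main difficulty is the nondegeneracy of the linearized self-similar problem, which is nonlocal and not self-adjoint. We reduce it to a scalar difference equation for a product of two Mellin transforms, and settle it by the argument principle.

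## 1. Introduction

### 1.1. The fractional Korteweg–de Vries equation

We study real-valued solutions of
$$\partial_tu-|D|^\alpha\partial_xu+\partial_x(u^2)=0,\qquad (t,x)\in\mathbb R\times\mathbb R,\tag{1.1}$$
where $|D|^\alpha$ is the Fourier multiplier with symbol $|\xi|^\alpha$. The flow preserves the mass $\int u^2$ and the energy $\int\frac12(|D|^{\alpha/2}u)^2-\frac13u^3$. The scaling $u\mapsto c^\alpha u(c^{1+\alpha}t,cx)$ preserves the equation and the $\dot H^{1/2-\alpha}$ norm. Thus $\alpha=\frac12$ is mass-critical and $\alpha=\frac13$ is energy-critical.

The Cauchy problem is locally well posed in $H^s$ for $s>\frac32$. An $H^\infty$ solution continues as long as $\partial_xu$ stays bounded [1]. Molinet, Pilod and Vento [21] proved that smooth solutions are global for $\frac23<\alpha\le1$. For $-1\le\alpha<0$, smooth solutions can break as in the Burgers equation; see Oh and Pasqualotto [22] and the references there.

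For $\alpha>0$ the dispersion has higher order than the nonlinearity, and the Burgers mechanism no longer applies. Linares, Pilod and Saut [16] and Klein and Saut [12] conjectured that blow-up nevertheless occurs for $0<\alpha\le\frac12$. They expected a mechanism of a different kind when $\alpha<\frac13$, a regime with no counterpart for the generalized KdV equations. We know of no published proof of blow-up for (1.1) with any $\alpha>0$.

### 1.2. Solitary waves and steady states

For $\alpha>\frac13$, equation (1.1) has solitary waves [7]. Eychenne [6] used them to construct $N$-soliton solutions in the mass-subcritical range. The blow-up results for critical and slightly supercritical equations of KdV type are also built on solitary waves [10, 14, 15, 17, 18].

For $\alpha<\frac13$ there are no such waves in the energy space [16]. We use instead two solutions of $|D|^\alpha U=U^2$ with infinite mass. The first is the singular steady state
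$$U_*(y)=A|y|^{-\alpha},$$
with $A>0$ given in Section 2.1. The second is a smooth steady state $W$, which oscillates around $U_*$ at infinity.

### 1.3. Self-similar solutions

Set $h=1+\alpha$, $\Lambda=\alpha+y\partial_y$, $T=1/h$ and $\lambda(t)=(1-ht)^{1/h}$. The function $\lambda^{-\alpha}U(x/\lambda)$ solves (1.1) if and only if
$$\Lambda U=|D|^\alpha U'-(U^2)'.\tag{1.2}$$

**Theorem 1.1 (Profiles).** *Let $0<\alpha<\frac13$. There is a sequence $(U_n)$ of smooth real solutions of (1.2) such that $U_n'\in H^\infty(\mathbb R)$ and $|y|^\alpha U_n(y)$ has finite limits at $\pm\infty$. Moreover $\|U_n\|_{L^\infty}\to\infty$, and $U_n\to U_*$ locally uniformly on $\mathbb R\setminus\{0\}$.*

Fix $\sigma\in(\frac12-\alpha,\frac12)$ and let $X^k=\dot H^\sigma\cap\dot H^k$, $k=1,2$. The space $C_c^\infty$ is dense in $X^k$, and we shall see that $U_n\in X^2$.

**Theorem 1.2 (Blow-up).** *Let $0<\alpha<\frac13$ and let $U$ be one of these profiles. There exist $\beta,\varrho_0,C>0$ and a finite-dimensional space $E\subset C_c^\infty(\mathbb R)$ with the following property. If $v_0\in H^\infty$ and $\varrho:=\|v_0-U\|_{X^2}\le\varrho_0$, then there is $e\in E$, with $\|e\|_{X^2}\le C\varrho$, such that the solution of (1.1) with data $v_0+e$ belongs to $C([0,T),H^\infty)$ and*
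$$\big\|\lambda(t)^\alpha u(t,\lambda(t)\,\cdot)-U\big\|_{X^2}\le C\varrho\,\lambda(t)^\beta,\qquad 0\le t<T.$$

Take $v_0\in C_c^\infty$, use $X^2\subset W^{1,\infty}$, and rescale. Since $\frac\alpha2<\frac12-\alpha$, we obtain the following.

**Corollary 1.3.** *For every $0<\alpha<\frac13$ there are data in $C_c^\infty(\mathbb R)$, arbitrarily small in the energy space $H^{\alpha/2}$, whose solution blows up at a finite time $T_*$, with*
$$\|u(t)\|_{L^\infty}\sim c_1(T_*-t)^{-\frac{\alpha}{1+\alpha}},\qquad \|\partial_xu(t)\|_{L^\infty}\sim c_2(T_*-t)^{-1},\qquad c_1,c_2>0.$$

**Remark 1.4.** The amplitude is unbounded, so this singularity is not wave breaking. We do not compute the number of unstable directions, and we do not claim that all large data blow up. The range $\frac13\le\alpha\le\frac12$ is not treated, since the construction needs $W$.

Self-similar profiles close to a singular steady state are known for the supercritical heat equation, by Troy [23], Budd and Qi [3], and Collot, Raphaël and Szeftel [4]. For the wave equation see Kim [11]. Our matching follows their idea, but those works rely on ordinary differential equations. Entire solutions and indicial roots of the supercritical fractional Lane–Emden equation are studied by Ao, Chan, González and Wei [2]. We prove here the facts about $W$ that we need.

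### 1.4. Outline of the proof

We look for a profile close to $W_\mu=\mu^{-\alpha}W(\cdot/\mu)$, with $\mu$ small, up to a Galilean transformation. The linearized problem can be solved uniformly in $\mu$, at the cost of a single scalar obstruction. Since $W$ oscillates around $U_*$, this obstruction oscillates in $\log\mu$. Its zeros give the profiles.

As in Mazzeo and Pacard [19], the uniform estimate is proved by contradiction. It rests on three Liouville theorems, for the regions $|y|\sim\mu$, $\mu\ll|y|\ll1$ and $|y|\gtrsim1$. The third, Proposition 2.4, is the main new step.

To localize the profiles, we follow the finite-codimensional stability scheme of [4, 20]. Compactness comes from Kato's local smoothing [9]. The unstable directions are handled by a topological argument, as in [5, 6].

Section 2 proves Theorem 1.1 assuming four propositions, which are established in Sections 3–5. Section 6 proves Theorem 1.2. The appendices contain the facts we need on the Mellin symbols and on transport operators.

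### 1.5. Notation

Throughout, $0<\alpha<\frac13$ and
$$\nu=\tfrac{1-\alpha}2,\qquad \delta=\nu-\alpha>0,\qquad \kappa=\tfrac12+\tfrac{5\alpha}4 .$$
Note that $2\alpha<\frac12+\alpha<\kappa<1$ and $\kappa-h=-\nu-\frac\alpha4$.

We write $I=|D|^{-\alpha}$ for convolution with $c_\alpha|y|^{\alpha-1}$. On odd functions, $I$ acts on $(0,\infty)$ through the positive symmetric kernel
$$K(y,z)=c_\alpha\big(|y-z|^{\alpha-1}-(y+z)^{\alpha-1}\big).$$
The even and odd parts of $f$ are $f_0$ and $f_1$. The Mellin transform is $\mathcal Mf(\zeta)=\int_0^\infty f(y)y^{-\zeta-1}dy$. Whenever a function $Z$ is given, we set
$$\varphi(y)=\int_0^yZ.$$
For bounded intervals $J'\Subset J$ and $s\ge0$, we use the standard interior estimate
$$\|v\|_{H^{s+\alpha}(J')}\lesssim\||D|^\alpha v\|_{H^s(J)}+\|\langle y\rangle^{-1/2}v\|_{L^2}.\tag{1.3}$$

## 2. Construction of the self-similar profiles

### 2.1. Mellin symbols

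For $j=0,1$ let
$$m_j(\zeta)=2^\alpha\frac{\Gamma(\frac{j+\alpha-\zeta}2)\Gamma(\frac{j+1+\zeta}2)}{\Gamma(\frac{j-\zeta}2)\Gamma(\frac{j+1-\alpha+\zeta}2)} .$$
The classical formula for Riesz potentials of powers gives, for $f$ of parity $j$,
$$\mathcal M(If)(\zeta)=m_j(\zeta)^{-1}\mathcal Mf(\zeta-\alpha),\qquad \alpha-1-j<\operatorname{Re}\zeta<j,\tag{2.1}$$
whenever the right side converges absolutely. In particular $U_*=I(U_*^2)$ with $A=m_0(-\alpha)$. The functional equation of $\Gamma$ gives
$$\zeta\,m_{1-j}(\zeta-1)=(\zeta-\alpha)\,m_j(\zeta).\tag{2.2}$$
Hence, if $\varphi$ has parity $j$ and $\varphi'=IG$, then
$$\mathcal MG(\zeta-h)=(\zeta-\alpha)\,m_j(\zeta)\,\mathcal M\varphi(\zeta),\qquad\alpha<\operatorname{Re}\zeta<1,\tag{2.3}$$
whenever the integrals converge absolutely. The next lemma is proved in Appendix A.

**Lemma 2.1.**

1. *In the strip $|\operatorname{Re}\zeta|\le1$, the only zero of $m_1-2A$ is $2\alpha$. The only zeros of $m_0-2A$ there are $\zeta_*=-\nu+i\theta$ and $\bar\zeta_*$, for some $\theta>0$. All three zeros are simple.*
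2. *If $x>-\nu$ and $\tau\ne0$, then $\tau\operatorname{Im}m_j(x+i\tau)<0$. Moreover $0<m_0(x)<2A$ for $-\nu\le x<0$, and $m_1(x)<2A<m_0(x)$ for $2\alpha<x<1$.*
3. *As $\tau\to+\infty$, $m_j(x+i\tau)=(\tau-i(x+\nu))^\alpha(1+O(\tau^{-2}))$. On a vertical line containing no zero of $m_j-2A$, the function $1/(m_j-2A)$ is a symbol of order $-\alpha$. It is therefore the Fourier transform of an integrable function.*

### 2.2. The steady state and the limiting problems

**Proposition 2.2 (Regular steady state).** *There is a smooth, even, positive solution of $W=I(W^2)$, nonincreasing on $(0,\infty)$, with $W(0)=1$ and $|W^{(k)}|\lesssim_k\langle y\rangle^{-\alpha-k}$. There are $C_1\in\mathbb C\setminus\{0\}$ and $\eta>0$ such that, for $0\le k\le3$,*
$$(y\partial_y)^k\big(W-U_*-\operatorname{Re}(C_1|y|^{\zeta_*})\big)=O(|y|^{-\nu-\eta}),\qquad|y|\to\infty.\tag{2.4}$$

**Proposition 2.3 (Inner and intermediate regions).** *In each of the following cases, $Z=0$.*

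1. *$Z\in C(\mathbb R)$, $|Z|\lesssim\langle y\rangle^{\kappa-1}$, $Z(0)=0$ and $Z=2I((W\varphi)')$.*
2. *$Z\in C(\mathbb R\setminus\{0\})$, $|Z|\lesssim|y|^{\kappa-1}$ and $Z=2I((U_*\varphi)')$.*

We call $(Z,a)$ an *outer solution with source $f$* if $a$ is a constant, $Z\in L^2\cap C(\mathbb R\setminus\{0\})$, $|Z|\lesssim|y|^{\kappa-1}$ for $|y|\le2$, and
$$Z=IG,\qquad G:=\Lambda\varphi+a+2(U_*\varphi)'-f,\qquad G\in L^2(|y|\ge2).\tag{2.5}$$

**Proposition 2.4 (Outer region).** *If $(Z,a)$ is a complex-valued outer solution with source $c|y|^{\zeta_*}$, $c\in\mathbb C$, then $c=a=0$ and $Z=0$.*

Let $\mathcal S$ be the real vector space of those $c\in\mathbb C$ for which $\operatorname{Re}(c|y|^{\zeta_*})$ is the source of a real outer solution. If $\mathcal S$ were $\mathbb C$, then $|y|^{\zeta_*}$ would be a source, contrary to Proposition 2.4. We fix $c_0\in\mathbb C\setminus\mathcal S$.

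### 2.3. The linear problem

For $0<\mu<1$ put
$$\varepsilon=\mu^\delta,\qquad\rho=(\mu^2+y^2)^{1/2},\qquad f_\mu=-\varepsilon^{-1}\Lambda W_\mu,\qquad g_\mu=\operatorname{Re}(c_0\rho^{\zeta_*}).$$
Since $\Lambda U_*=0$, Proposition 2.2 gives
$$|f_\mu^{(k)}|+|g_\mu^{(k)}|\lesssim\rho^{-\nu-k}\quad(k\le2),\qquad f_\mu-\operatorname{Re}(\gamma_\mu|y|^{\zeta_*})\to0,\tag{2.6}$$
where $\gamma_\mu=-(\alpha+\zeta_*)C_1\mu^{-i\theta}$. The limit is locally uniform on $\mathbb R\setminus\{0\}$ as $\mu\to0$. Define
$$\|Z\|_\mu=\sup_{|y|\le2}\rho^{1-\kappa}|Z|+\|Z\|_{H^1(|y|\ge1)}.$$
Call a real function $b$ *admissible* if $b(0)=0$, $b'\in H^1$ and $\|b'\|_\mu\le\varepsilon^{1/2}$. Given $t\in\mathbb R$, we seek $(Z,a,d)\in H^1\times\mathbb R^2$ with
$$\Lambda\varphi+a-|D|^\alpha Z+2(W_\mu\varphi)'+bZ=tf_\mu+dg_\mu,\qquad Z(0)=0.\tag{2.7}$$

**Proposition 2.5 (Uniform estimate).** *There are $M,\mu_0>0$ such that, for $\mu<\mu_0$ and admissible $b$, problem (2.7) has a unique solution. It satisfies*
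$$\|Z\|_\mu+|a|+|d|\le M|t|,\qquad\|Z\|_{H^1}\le C(\mu)|t|,\tag{2.8}$$
*where $C(\mu)$ is locally bounded on $(0,\mu_0)$. There is a nonzero $\mathbb R$-linear map $\ell:\mathbb C\to\mathbb R$ such that, for $t=1$,*
$$d=\ell(\gamma_\mu)+o(1)\quad\text{as }\mu\to0,\text{ uniformly in }b.\tag{2.9}$$

### 2.4. Proof of Theorem 1.1 assuming Propositions 2.2–2.5

*Step 1: fixed point.* We have $\ell(\gamma_\mu)=r_0\cos(\theta\log\mu+\theta_0)$ with $r_0>0$. By (2.9), there are intervals $[\mu_-,\mu_+]$ arbitrarily close to $0$, with $\mu_+=e^{\pi/\theta}\mu_-$, such that for $t=1$ and every admissible $b$,
$$d<0\ \text{ at }\mu_-,\qquad d>0\ \text{ at }\mu_+.$$
On such an interval, $\|\cdot\|_{\mu_-}\le\|\cdot\|_\mu\le e^{\pi/\theta}\|\cdot\|_{\mu_-}$. Let
$$\mathcal B=\Big\{\tilde Z\in H^1:\ \|\tilde Z\|_{\mu_-}\le M,\ \|\tilde Z\|_{H^1}\le\sup_{[\mu_-,\mu_+]}C(\mu)\Big\}.$$
This set is convex, and compact and metrizable in the weak topology.

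For $(\tilde Z,\mu)\in\mathcal B\times[\mu_-,\mu_+]$, the function $b=2\varepsilon\int_0^y\tilde Z$ is admissible if $\mu_+$ is small. Solve (2.7) with $t=1$, and map $(\tilde Z,\mu)$ to $(Z,\Pi(\mu-d))$, where $\Pi$ is the nearest-point projection onto $[\mu_-,\mu_+]$. By (2.8), this maps $\mathcal B\times[\mu_-,\mu_+]$ into itself. It is continuous, because weak limits of solutions are solutions and solutions are unique. The Schauder–Tychonoff theorem gives a fixed point. The signs at the endpoints force $d=0$.

At this fixed point, $V=W_\mu+\varepsilon\varphi$ satisfies $\Lambda V+\varepsilon a=|D|^\alpha V'-(V^2)'$. Hence
$$U(y)=V(y+2a_0)+a_0,\qquad a_0=\varepsilon a/\alpha,$$
solves (1.2), and $U'\in H^1$. We have $U(-2a_0)=\mu^{-\alpha}+O(\varepsilon)$. Also $U\to U_*$ locally uniformly away from $0$ as $\mu\to0$.

*Step 2: regularity.* Suppose $U'\in H^k$ with $k\ge1$. Differentiating (1.2) $k+1$ times, we find that $v=U^{(k+1)}\in L^2$ satisfies
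$$\big(h+k+2(k+2)U'\big)v+(y+2U)v'-|D|^\alpha v'=-\sum_{i=2}^k\tbinom{k+2}{i}U^{(i)}U^{(k+2-i)}\in H^1 .$$
Lemma B.1(3) gives $v\in H^1$. Thus $U'\in H^\infty$.

*Step 3: decay.* For $y\ge1$, the function $N=y^\alpha U$ satisfies
$$|N'|\le y^{\alpha-1}\big||D|^\alpha U'\big|+2y^{-1}|U'||N| .$$
Both $y^{\alpha-1}|D|^\alpha U'$ and $y^{-1}U'$ are integrable, by Cauchy–Schwarz. By Gronwall's lemma, $N$ is bounded and has a limit. The same holds at $-\infty$. This proves Theorem 1.1. ∎

By (1.2) we now have $\Lambda U\in L^2$. So the piece of $U$ at $|y|\sim2^n$ in a smooth dyadic partition has $L^2$ norm $O(2^{n(1/2-\alpha)})$ and $\dot H^1$ norm $O(2^{-n(1/2+\alpha)})$. Interpolating and summing gives $U\in\dot H^\sigma$. Hence $U\in X^2$.

## 3. The regular steady state

### 3.1. Improvement of decay

**Lemma 3.1.** *Let $-1<\gamma_1<\gamma'<\gamma<1$, and assume that $m_j-2A$ has no zero with real part $\gamma$ or $\gamma'$. Let $\phi,r$ be continuous on $(0,\infty)$, with absolutely convergent Mellin transforms satisfying $(m_j-2A)\mathcal M\phi=\mathcal Mr$ on $\operatorname{Re}\zeta=\gamma$. Assume $r=O(y^\gamma)$ at $0$ and $r=O(y^{\gamma_1})$ at infinity. Then*
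$$\phi=\sum c_\zeta y^\zeta+O(y^{\gamma'}),$$
*where the sum runs over the zeros of $m_j-2A$ with $\gamma'<\operatorname{Re}\zeta<\gamma$.*

*Proof.* Let $k_\gamma$ be the inverse Mellin transform of $1/(m_j-2A)$ on $\operatorname{Re}\zeta=\gamma$. By Lemma 2.1, $y^{-\gamma}k_\gamma\in L^1(dy/y)$, and $\phi$ is the multiplicative convolution of $k_\gamma$ with $r$. By the residue theorem, $k_\gamma-k_{\gamma'}$ is a linear combination of the powers $y^\zeta$ in the statement. The convolution of $y^\zeta$ with $r$ is $\mathcal Mr(\zeta)y^\zeta$. The convolution of $k_{\gamma'}$ with $r$ is $O(y^{\gamma'})$, since $y^{-\gamma'}r$ is bounded. ∎

We also use the following case of a theorem of Frank, Lenzmann and Silvestre.

**Theorem 3.2** ([8, Theorem 1]). *Let $V$ be bounded, Lipschitz, even and nondecreasing in $|y|$. Let $\psi$ be a bounded even solution of $|D|^\alpha\psi+V\psi=0$ on $\mathbb R$ that vanishes at infinity. If $\psi(0)=0$, then $\psi=0$.*

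### 3.2. Proof of Proposition 2.2

*Step 1: existence.* Let $0<\epsilon<1$. Consider the convex set of continuous even functions $f:[-1,1]\to[0,1]$ that are nonincreasing in $|y|$. Send $f$ to $I((f^2+\epsilon)\mathbf 1_{[-1,1]})$ divided by its value at $0$. This is a compact continuous map of the set into itself, so it has a fixed point. After a dilation we obtain $R_\epsilon\gtrsim1$ and an even function, nonincreasing in $|y|$, with
$$W_\epsilon=I\big((W_\epsilon^2+\epsilon)\mathbf 1_{[-R_\epsilon,R_\epsilon]}\big),\qquad W_\epsilon(0)=1 .$$
These functions are uniformly $C^\alpha$. For $0<y\le R_\epsilon$, monotonicity gives $W_\epsilon(y)\gtrsim y^\alpha W_\epsilon(y)^2$, so $W_\epsilon(y)\lesssim y^{-\alpha}$. Let $W$ be a locally uniform limit along a sequence $\epsilon\to0$.

Suppose $R_\epsilon\to R<\infty$ along a subsequence. Then $W=If$ with $f=W^2\mathbf 1_{[-R,R]}$. Since $f$ has bounded variation, $W$ is locally absolutely continuous. The function $P(c)=\int f(y)W(cy)\,dy$ satisfies $P(c)=c^{\alpha-1}P(1/c)$, so $P'(1)=-\nu P(1)$. Integrating by parts in $P'(1)$, we get
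$$\tfrac23RW(R)^3=\big(\tfrac13-\nu\big)\int_{-R}^RW^3<0,$$
which is absurd.

Hence $R_\epsilon\to\infty$. Passing to the limit in $W_\epsilon(y)-W_\epsilon(0)$ shows that $W-I(W^2)$ is constant. The constant is zero, because both terms vanish at infinity. Repeated use of (1.3), for $W$ and for its rescalings $R^\alpha W(R\,\cdot)$, gives smoothness and the bounds on the derivatives.

*Step 2: convergence to $U_*$.* The function $v(s)=e^{\alpha s}W(e^s)$ has bounded derivatives of all orders and decays exponentially at $-\infty$. It solves $v=k*v^2$, where
$$\hat k(\tau)=1/m_0(-\alpha+i\tau)$$
and $e^{\eta|s|}k\in L^1$ for some $\eta>0$. Let $\chi$ be smooth, equal to $1$ for $s\le0$ and to $0$ for $s\ge1$. Put $f=v^2$ and $f_S=\chi(\cdot-S)f$. Then
$$-\frac1{2\pi}\int\tau\operatorname{Im}\hat k(\tau)\,|\hat f_S|^2d\tau=\int f_S\,(k*f_S)'=-\frac13\int\chi'(\cdot-S)v^3-\int f_S\,k*(f-f_S)'.\tag{3.1}$$
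The right side is bounded in $S$. It tends to $0$ if $v(+\infty)=0$.

By Lemma 2.1, $\tau\operatorname{Im}\hat k(\tau)>0$ for $\tau\ne0$. Therefore $\vartheta*f\in L^2$ whenever $\hat\vartheta\in C_c^\infty(\mathbb R\setminus\{0\})$. Every locally uniform limit of translates $f(\cdot+s_n)$, $s_n\to\infty$, is then bounded with spectrum in $\{0\}$. So it is constant. The constant solutions of $v=k*v^2$ are $0$ and $A$, and by continuity $v$ converges to one of them.

If the limit were $0$, (3.1) would give $\vartheta*f=0$ for all such $\vartheta$. Then $f$ would be constant, which is false. Thus $v(+\infty)=A$.

*Step 3: expansion.* We have $v-A=k_1*(v-A)^2$ with $\hat k_1(\tau)=1/(m_0(-\alpha+i\tau)-2A)$. By Lemma 2.1 on nearby lines, $e^{\eta|s|}k_1\in L^1$ for some $\eta>0$. So $N(S)=\sup_{s\ge S}|v-A|$ satisfies
$$N(2S)\le CN(S)^2+Ce^{-\eta S}.$$
As $N\to0$, it decays exponentially.

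Now $\phi=W-U_*$ satisfies $(m_0-2A)\mathcal M\phi=\mathcal M(y^\alpha\phi^2)$ on a line slightly to the left of $\operatorname{Re}\zeta=-\alpha$. If $\phi=O(y^{-\alpha-\eta})$, then $y^\alpha\phi^2=O(y^{-\alpha-2\eta})$. Finitely many applications of Lemma 3.1 give (2.4) for $k=0$, with some $C_1\in\mathbb C$. Interpolation with the bounds on high derivatives of $v$ gives the cases $k\le3$, with a smaller $\eta$.

*Step 4: $C_1\ne0$.* Let $0<\eta\le\alpha/2$, and let $Y_{\pm\eta}$ be the even functions in $L^2(\langle y\rangle^{\pm2\eta}dy)$. Consider the symmetric operator $\mathcal T=\sqrt{2W}\,I\sqrt{2W}$ on these spaces.

Modulo compact operators, we may restrict to $|y|>1$ and replace $W$ by $U_*$. The substitution $f(y)=y^{\eta-1/2}g(\log y)$ then turns $1-\mathcal T$ on $Y_{-\eta}$ into a Wiener–Hopf operator on $L^2(0,\infty)$. Its kernel is integrable, and its symbol is
$$1-2A/m_0(-\nu+\eta+i\tau).$$
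By Lemma 2.1, this symbol does not vanish and has winding number $1$. Krein's theorem [13] states that such an operator is Fredholm, with index equal to the winding number up to sign. By duality, and since $Y_\eta\subset Y_{-\eta}$,
$$\dim\ker_{Y_{-\eta}}(1-\mathcal T)-\dim\ker_{Y_\eta}(1-\mathcal T)=1.\tag{3.2}$$

An element of the first kernel has the form $\sqrt{2W}\psi$, with $\psi=2I(W\psi)$ and $W\psi\in L^2$. By the Hardy–Littlewood–Sobolev inequality, $\psi\in L^{2/(1-2\alpha)}$. Repeated use of Young's inequality shows that $\psi$ is bounded, continuous and vanishes at infinity. By Theorem 3.2, the first kernel has dimension at most one. So the second is trivial.

Differentiating $W_\mu=I(W_\mu^2)$ in $\mu$ gives $\Lambda W=2I(W\Lambda W)$, and $\Lambda W(0)=\alpha\ne0$. If $C_1$ were zero, (2.4) would put $\sqrt{2W}\Lambda W$ in $Y_\eta$ for small $\eta$. This is a contradiction. ∎

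## 4. Proof of the Liouville theorems

### 4.1. Proof of Proposition 2.3

We may assume that $\varphi$ has parity $j$.

In case (2), the bounded function $e^{(1-\kappa)s}Z(e^s)$ is fixed by convolution with an integrable kernel. By (2.3), the Fourier transform of this kernel is $2A/m_j(\kappa+i\tau)$, which never equals $1$. Wiener's lemma gives $Z=0$.

In case (1), we have $|\varphi|\lesssim\min(|y|,|y|^\kappa)$. For $\kappa<\operatorname{Re}\zeta<1$, (2.3) gives
$$m_j\,\mathcal M\varphi=\mathcal M(2y^\alpha W\varphi).\tag{4.1}$$
Apply Lemma 3.1 with $r=2(y^\alpha W-A)\varphi$. Since $y^\alpha W-A=O(y^{-\delta})$, each application lowers the growth exponent of $\varphi$ by almost $\delta$, until a zero of $m_j-2A$ is reached.

If $j=0$, we obtain $\varphi=O(y^\gamma)$ at infinity for some $\gamma<0$. The function $\varphi-2I(W\varphi)$ is constant and vanishes at infinity, so $|D|^\alpha\varphi=2W\varphi$. Since $\varphi(0)=0$, Theorem 3.2 gives $\varphi=0$.

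If $j=1$, we obtain $\varphi=cy^{2\alpha}+O(y^\gamma)$ at infinity, with $\gamma<2\alpha$. We may assume $c\ge0$. By (4.1) and (2.1), $\varphi=\mathcal K\varphi$ on $(0,\infty)$, where
$$\mathcal Kf(y)=2\int_0^\infty K(y,z)W(z)f(z)\,dz .$$
The function $\Theta=-W'\ge0$ also satisfies $\Theta=\mathcal K\Theta$. Hence $\Theta>0$, and Fatou's lemma gives $\Theta'(0)>0$.

Choose $t$ so that $\psi=\varphi-t\Theta$ vanishes at $1$. The negative part of $\psi$ satisfies $\psi_-\le\mathcal K\psi_-$. Since $c\ge0$, $\gamma<2\alpha$ and $W\Theta\lesssim\langle y\rangle^{-1-2\alpha}$, the integral $\int_0^\infty W\Theta\psi_-$ is finite. By symmetry of $K$ it equals $\int_0^\infty W\Theta\,\mathcal K\psi_-$. Thus $\psi_-=\mathcal K\psi_-$ almost everywhere.

As $K>0$, it follows that $\psi$ has one sign. Then $\mathcal K\psi(1)=\psi(1)=0$ forces $\psi=0$. Finally, $\varphi'(0)=0$ gives $t=0$. ∎

### 4.2. Proof of Proposition 2.4

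*Step 1: the difference equation.* Put
$$H=G-2(U_*\varphi)'=\Lambda\varphi+a-c|y|^{\zeta_*}.$$
Since $Z\in L^2$, we have $|\varphi|\lesssim|y|^{1/2}$, and so $H\in L^2(|y|\ge1)$. Also $\Lambda\varphi=O(|y|^\kappa)$ near $0$. For $j=0,1$ define
$$\Psi_j(z)=\int_0^1\Lambda\varphi_j\,y^{-z-1}dy+\int_1^\infty H_j\,y^{-z-1}dy-(1-j)\Big(\frac az+\frac c{\zeta_*-z}\Big).$$
These functions are meromorphic on $-\frac12<\operatorname{Re}z<\kappa$. They are bounded for large $|\operatorname{Im}z|$ in closed substrips. The function $\Psi_1$ has no pole, and $\Psi_0$ has at most two simple poles.

Integrating the powers explicitly, we find
$$\Psi_j=\mathcal MH_j\ \text{ for }-\tfrac12<\operatorname{Re}z<-\nu,\qquad\Psi_j=(\alpha+z)\mathcal M\varphi_j\ \text{ for }\tfrac12<\operatorname{Re}z<\kappa .$$
Let $\frac12+\alpha<\operatorname{Re}\zeta<\kappa$. Then $\zeta$ lies in the second strip and $\zeta-h$ lies in the first. The Mellin transform of $G$ converges absolutely at $\zeta-h$, and (2.3) gives
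$$\Psi_{1-j}(\zeta-h)=q_j(\zeta)\Psi_j(\zeta),\qquad q_j(\zeta)=\frac{\zeta-\alpha}{\zeta+\alpha}\big(m_j(\zeta)-2A\big).\tag{4.2}$$
The product $F=\Psi_0\Psi_1$ therefore satisfies the scalar equation
$$F(\zeta-h)=q(\zeta)F(\zeta),\qquad q=q_0q_1.\tag{4.3}$$

Assume $F\not\equiv0$. Choose $x\in(\frac12+\alpha,\kappa)$ such that $F$ has no zero on $\operatorname{Re}z=x$. By (4.3) it has none on $\operatorname{Re}z=x-h$ either.

*Step 2: the argument of $q$.* Let $\tau$ increase from $-\infty$ to $+\infty$. By Lemma 2.1, $m_j(x+i\tau)-2A$ passes from the upper to the lower half-plane, and its principal argument tends to $0$ at both ends. It crosses the real axis on the positive side for $j=0$ and on the negative side for $j=1$. The factor $(\zeta-\alpha)/(\zeta+\alpha)$ does not wind. So the total variation of $\arg q(x+i\tau)$ is $+2\pi$.

By Lemma 2.1(3), the principal argument satisfies
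$$\lim_{|\tau|\to\infty}\tau\operatorname{Arg}q(x+i\tau)=4\alpha-2\alpha(x+\nu)>0.\tag{4.4}$$

*Step 3: counting zeros and poles.* For large $|\tau|$ set
$$J(\tau)=\int_{x-h}^x\log|F(\xi+i\tau)|\,d\xi .$$
This function is continuous and bounded above. Except at the heights of the zeros of $F$, the Cauchy–Riemann equations show that $-J'(\tau)$ is the variation of $\arg F$ along the segment, from left to right. By (4.3),
$$J'(\tau)=\operatorname{Arg}q(x+i\tau)+2\pi n(\tau),\qquad n(\tau)\in\mathbb Z .$$
By the argument principle, $n$ is nondecreasing on each of the two half-lines where $|\tau|$ is large.

If $n(\tau_0)\ge0$ for some large positive $\tau_0$, then (4.4) gives $J'\gtrsim1/\tau$ beyond $\tau_0$. Then $J\to+\infty$, which is impossible. So $n(\tau)\le-1$ for large $\tau$. In the same way, $n(-\tau)\ge1$.

Let $N_0$ and $N_\infty$ be the numbers of zeros and poles of $F$ in the rectangle $[x-h,x]+i[-\tau,\tau]$. The argument principle, (4.3) and Step 2 give
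$$N_0-N_\infty=n(\tau)-n(-\tau)-1\le-3 .$$
But $F$ has at most two poles. Hence $F\equiv0$.

So one of the $\Psi_j$ vanishes identically, and by (4.2) both do. Thus $\varphi=0$ and $G=0$. Then $a=c|y|^{\zeta_*}$ for all $y\neq0$, which gives $a=c=0$. ∎

## 5. Proof of the uniform estimate

### 5.1. Preliminary bounds

Let $(Z,a,d)$ solve (2.7). Put $N=\|Z\|_\mu+|a|+|d|+|t|$ and $G=|D|^\alpha Z$, so that $Z=IG$. Since $\kappa>\frac12$, we have $\|Z\|_{L^2}\lesssim N$ and $|\varphi|\lesssim N\rho^\kappa$. The equation and (2.6) give
$$|(W_\mu\varphi)'|\lesssim N\rho^{\kappa-h},\qquad|G-2(W_\mu\varphi)'|\lesssim N\rho^{\kappa-h+\alpha/4}\qquad(|y|\le2).\tag{5.1}$$
Splitting $Z$ with a cutoff that varies in $1<|y|<\frac32$ gives $\|G\|_{L^2(|y|\ge2)}\lesssim N$.

Multiplication by a Lipschitz function preserves $H^s_{\rm loc}$ for $0\le s\le1$. Iterating (1.3), we therefore get, for each interval $J\Subset\mathbb R\setminus\{0\}$ and uniformly in $\mu$,
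$$\|Z\|_{H^{1+\alpha}(J)}\lesssim_J\|\langle y\rangle^{-1/2}Z\|_{L^2}+|a|+|d|+|t|.\tag{5.2}$$
The same estimate holds for $J=(-2,2)$, with a constant depending on $\mu$. So the second bound in (2.8) follows from the first.

Consider a sequence of solutions with $\mu_n\to0$ and $N_n\lesssim1$. Along a subsequence, $(a_n,d_n,t_n,\gamma_{\mu_n})\to(a,d,t,\gamma)$. Moreover $Z_n\to Z$ weakly in $L^2$ and, by (5.2), locally uniformly away from $0$. We pass to the limit in $Z_n=IG_n$, using dominated convergence on $|y|\le2$ and weak $L^2$ convergence on $|y|\ge2$. We find that
$$(Z,a)\text{ is an outer solution with source }\operatorname{Re}\big((t\gamma+dc_0)|y|^{\zeta_*}\big).\tag{5.3}$$

### 5.2. The a priori estimate

Suppose that the first bound in (2.8) fails for all $M,\mu_0$. Then there are solutions with
$$\mu_n\to0,\qquad t_n\to0,\qquad\|Z_n\|_{\mu_n}+|a_n|+|d_n|=1 .$$

*Step 1: the outer region.* By (5.3), $dc_0\in\mathcal S$, so $d=0$. Proposition 2.4 then gives $Z=0$ and $a=0$. Dominated convergence near $0$ shows that $\langle y\rangle^{-1/2}Z_n\to0$ in $L^2$. By (5.2),
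$$Z_n\to0\quad\text{in }H^{1+\alpha}_{\rm loc}(\mathbb R\setminus\{0\}).\tag{5.4}$$

*Step 2: the region near infinity.* We drop the index $n$. With $B=y+2W_\mu+b$, the derivative of (2.7) is
$$\mathcal LZ:=(h+4W_\mu'+b')Z+BZ'-|D|^\alpha Z'+2W_\mu''\varphi=tf_\mu'+dg_\mu'.\tag{5.5}$$
Let $\chi$ be smooth, zero for $|y|\le R$ and one for $|y|\ge R+1$. The function $Y=\chi Z$ satisfies
$$hY+BY'-|D|^\alpha Y'=-(4W_\mu'+b')Y+\mathcal R,$$
$$\mathcal R=\chi(tf_\mu'+dg_\mu'-2W_\mu''\varphi)+B\chi'Z-[|D|^\alpha\partial_y,\chi]Z .$$
Fix $R$ large. For large $n$, both $B'-1$ and $4W_\mu'+b'$ are small in $H^1(|y|\ge R)$. Apply Lemma B.1(1) to this equation and to its derivative. The coefficients $h-B'/2$ and $h+B'/2$ are at least $\frac14$ on the support of $Y$. After absorbing the first term on the right, we get $\|Y\|_{H^1}\lesssim\|\mathcal R\|_{H^1}$.

The first two terms of $\mathcal R$ tend to zero in $H^1$, by (2.6), (5.4) and the decay of $W_\mu''$ and $W_\mu'''$. For the commutator, write $Z=\chi_1Z+(1-\chi_1)Z$, where $\chi_1\in C_c^\infty(\mathbb R\setminus\{0\})$ equals one near $\operatorname{supp}\chi'$.

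The commutator maps $H^{1+\alpha}$ to $H^1$, so the first part tends to zero by (5.4). On the second part it acts through a constant multiple of the kernel
$$(\chi(z)-\chi(y))(1-\chi_1(z))\operatorname{sgn}(y-z)|y-z|^{-2-\alpha}.$$
This kernel vanishes near the diagonal and is Hilbert–Schmidt from $L^2$ to $H^1$. Since $Z_n\rightharpoonup0$, the second part also tends to zero. With (5.4), we conclude that $\|Z_n\|_{H^1(|y|\ge1)}\to0$.

*Step 3: the region near the origin.* By Steps 1 and 2, there are points $y_n\to0$ with $r_n^{1-\kappa}|Z_n(y_n)|\to1$, where $r_n=(\mu_n^2+y_n^2)^{1/2}$. We may assume $\mu_n/r_n\to\bar\mu\in[0,1]$. Set
$$\tilde Z_n(y)=r_n^{1-\kappa}Z_n(r_ny),\qquad\tilde G_n(y)=r_n^{h-\kappa}G_n(r_ny),$$
so that $\tilde Z_n=I\tilde G_n$. On compact sets, the region $|y|\ge2/r_n$ contributes $O(r_n^{1-\kappa})$ to $I\tilde G_n$. In the remaining region, (5.1) gives
$$|\tilde G_n|\lesssim(\mu_n^2/r_n^2+y^2)^{(\kappa-h)/2},\qquad\tilde G_n=2(W_{\mu_n/r_n}\tilde\varphi_n)'+O(r_n^{\alpha/4}|y|^{\kappa-h}).$$
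The Hölder estimate for $I$ gives a subsequence of $\tilde Z_n$ that converges locally uniformly. The convergence holds on $\mathbb R$ if $\bar\mu>0$, and on $\mathbb R\setminus\{0\}$ if $\bar\mu=0$. In the second case $|y_n|/r_n\to1$. In both cases the limit is therefore nonzero.

By dominated convergence, the limit satisfies the hypotheses of Proposition 2.3(1), after a dilation, if $\bar\mu>0$. It satisfies those of Proposition 2.3(2) if $\bar\mu=0$. This contradiction proves (2.8).

### 5.3. End of the proof of Proposition 2.5

The map $Z\mapsto W_\mu''\varphi$ is compact on $H^1$. By Lemma B.1(2), $\mathcal L$ is Fredholm of index zero from its maximal domain in $H^1$ to $H^1$. So the map
$$(Z,d)\mapsto(\mathcal LZ-dg_\mu',\,Z(0))$$
also has index zero. Equation (5.5) is equivalent to the equation in (2.7) for some constant $a$. The a priori estimate shows that this map is injective, so it is bijective. This gives existence and uniqueness.

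Take $t=1$. By (5.3), every limit point $(\gamma,d)$ of $(\gamma_\mu,d)$ as $\mu\to0$ satisfies $\gamma+dc_0\in\mathcal S$. The limit points of $\gamma_\mu$ fill a circle of positive radius, because $C_1\neq0$. Hence $\mathbb C=\mathcal S\oplus\mathbb Rc_0$. Define $\ell$ by $\gamma+\ell(\gamma)c_0\in\mathcal S$. Then $\ell(c_0)=-1$, and (2.9) follows by compactness. ∎

## 6. Construction of the blow-up solutions

Write $u(t,x)=\lambda^{-\alpha}(U+w)(s,x/\lambda)$ with $s=-\log\lambda$. Then
$$\partial_sw+\Lambda w=|D|^\alpha w'-2(Uw)'-(w^2)'.\tag{6.1}$$
Let $S(s)$ be the flow of (6.1) without its last term. In the variables $(t,x)$, the linear equation has smooth bounded coefficients, and the energy method solves it in $H^\infty$. The computations below are justified in those variables. They extend $S(s)$ by density to a strongly continuous semigroup on $X^1$.

### 6.1. Energy estimates

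**Lemma 6.1.** *There are $q\in(0,1)$ and $C,R,\epsilon_0>0$ with the following property. Let $w$ solve either the linear equation, with $k=1$, or (6.1), with $k=2$ and $\|w\|_{X^2}\le\epsilon_0$. Then $\|w(s)\|_{X^k}\le C\|w(0)\|_{X^k}$ for $0\le s\le1$, as long as these assumptions hold. If they hold on $[0,1]$, then*
$$\|w(1)\|_{X^k}^2\le q^2\|w(0)\|_{X^k}^2+C\int_0^1\|w\|_{L^2(-R,R)}^2\,ds.\tag{6.2}$$

*Proof.* Let $\mathcal N=2Uw$ or $2Uw+w^2$, according to the case. For $r=\sigma$ and $r=k$,
$$\frac12\frac d{ds}\|w\|_{\dot H^r}^2=-\big(r+\alpha-\tfrac12\big)\|w\|_{\dot H^r}^2-\langle w,\mathcal N'\rangle_{\dot H^r},$$
and $r+\alpha-\frac12>0$. For $r=\sigma$, bound the last term by $\|w\|_{\dot H^{2\sigma}}\|\mathcal N'\|_{L^2}$. For $r=k$, use the Leibniz rule and integrate by parts in the top-order term.

The cubic terms are $O(\|w\|_{X^2}^3)$. Outside a large interval, $U$ is small in $L^\infty$ and $U'$ is small in $H^3$. Since $X^k\subset L^\infty$, there are $c,R>0$ such that
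$$\frac d{ds}\|w\|_{X^k}^2\le-c\|w\|_{X^k}^2+C\|w\|_{H^k(-R,R)}^2.\tag{6.3}$$
This proves the first assertion.

The function $z=\partial_y^kw$ solves $\partial_sz+Bz'-|D|^\alpha z'=F$. Here $B=y+2U$ or $y+2U+2w$, and $\|F\|_{L^2}\lesssim\|w\|_{X^k}$. Take $\psi\in C_c^\infty$ equal to one on $[-R,R]$, and let $\chi(y)=\int_0^y\psi^2$. Because $\alpha<1$, the symbolic calculus shows that
$$[\chi,|D|^\alpha\partial_y]+h\,\psi|D|^\alpha\psi$$
is bounded on $L^2$. The low-frequency parts of the multipliers are bounded separately. Since $(\chi B)'$ is bounded, we get
$$\frac d{ds}\int\chi z^2+h\big\||D|^{\alpha/2}(\psi z)\big\|_{L^2}^2\lesssim\|w\|_{X^k}^2 .$$
Thus $\int_0^1\|\psi z\|_{H^{\alpha/2}}^2\,ds\lesssim\|w(0)\|_{X^k}^2$. For every $\epsilon>0$, compactness of the Sobolev embedding gives
$$\|w\|_{H^k(-R,R)}^2\le\epsilon\|\psi z\|_{H^{\alpha/2}}^2+C_\epsilon\|w\|_{L^2(-R,R)}^2 .$$
Insert this in (6.3), integrate, and take $\epsilon$ small. This gives (6.2). ∎

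### 6.2. Spectral decomposition

For the linear flow, the map $w(0)\mapsto w|_{(0,1)\times(-R,R)}$ is compact from $X^1$ to $L^2$, by the Aubin–Lions lemma. By (6.2), the essential norm of $S(1)$ on $X^1$ is at most $q$. Its spectrum in $|z|>q$ therefore consists of isolated eigenvalues of finite multiplicity.

Choose $\beta>0$ with $e^{-\beta}>q$ and no spectrum on $|z|=e^{-\beta}$. Let $P$ be the spectral projection for $|z|>e^{-\beta}$. It is real, has finite rank, and commutes with $S(s)$. For some $\beta_1>0$,
$$\|S(s)(1-P)\|_{X^1\to X^1}\lesssim e^{-(\beta+\beta_1)s}.$$
On $\operatorname{ran}P$ we have $S(s)=e^{s\mathcal A}$. After decreasing $\beta_1$, there is a Euclidean norm on $\operatorname{ran}P$ for which $\langle\mathcal Ap,p\rangle\ge(\beta_1-\beta)|p|^2$.

By density, choose a linear map $\mathcal E:\operatorname{ran}P\to C_c^\infty$ with $P\mathcal E=\mathrm{Id}$. Let $E$ be its range.

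### 6.3. Proof of Theorem 1.2

We may assume $\varrho>0$. For $p\in\operatorname{ran}P$ with $|p|\le\varrho$, take
$$e=\mathcal E\big(p-P(v_0-U)\big).$$
Then $Pw(0)=p$ and $\|w(0)\|_{X^2}\lesssim\varrho$. Consider the bootstrap estimates
$$|Pw(s)|\le\varrho e^{-\beta s},\qquad\|w(s)\|_{X^2}\le L\varrho e^{-\beta s}.\tag{6.4}$$
We have $\|(w^2)'\|_{X^1}\lesssim\|w\|_{X^2}^2$. While (6.4) holds, Duhamel's formula for $(1-P)w$ therefore gives
$$\|w(s)\|_{X^1}\le C(\varrho+L^2\varrho^2)e^{-\beta s}.$$
Apply Lemma 6.1 with $k=2$ on successive unit intervals. Since $q<e^{-\beta}$, we obtain
$$\|w(s)\|_{X^2}\le C'(\varrho+L^2\varrho^2)e^{-\beta s},$$
with $C'$ independent of $L$. Fix $L=4C'$ and take $\varrho_0$ small. The second estimate in (6.4) is then strictly improved. It controls $\partial_xu$, so the $H^\infty$ solution continues for as long as the first estimate holds.

At any time when $e^{\beta s}|Pw|=\varrho$, we have
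$$\frac d{ds}\big(e^{2\beta s}|Pw|^2\big)\ge2\beta_1\varrho^2-CL^2\varrho^3>0 .$$
Suppose that the exit time $s_*(p)$ from (6.4) is finite for every $p$. By this transversality and the continuity of the flow, $s_*$ is continuous. It vanishes when $|p|=\varrho$. So $p\mapsto e^{\beta s_*}Pw(s_*)$ is a continuous retraction of the ball $|p|\le\varrho$ onto its boundary, which is impossible.

Hence (6.4) holds for all $s\ge0$ for some $p$. Since $e^{-s}=\lambda$, Theorem 1.2 follows. ∎

## Appendix A. Proof of Lemma 2.1

Put $\omega=\zeta+\nu$ and $x_n=j+\nu+2n$. The product formula for $\Gamma$ gives
$$m_j(\zeta)=m_j(-\nu)\prod_{n\ge0}\frac{1-\omega^2/x_n^2}{1-\omega^2/(x_n+\alpha)^2},\qquad m_j(-\nu)>0 .$$
The intervals $[x_n^2,(x_n+\alpha)^2]$ are disjoint. So, when $\operatorname{Im}\omega^2>0$, the arguments of the factors add up to a number in $(-\pi,0)$. This proves the first assertion in (2). It also shows that $m_j=2A$ requires $\omega^2$ to be real.

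For real $\omega^2<(x_0+\alpha)^2$, the function $m_j$ decreases from $+\infty$ to $-\infty$, with negative derivative in $\omega^2$. It therefore takes the value $2A$ exactly once in this range.

For $j=1$, (2.2) at $\zeta=-\alpha$ gives $m_1(-1-\alpha)=2A$. By evenness in $\omega$, $m_1(2\alpha)=2A$. This proves the assertions about $m_1$, and shows that $m_1\ge2A$ on $[-1-\alpha,2\alpha]$. By (2.2) again,
$$m_0(x)=\frac{x}{x-\alpha}\,m_1(x-1)>2A\qquad(\alpha<x\le1).$$

For the remaining assertions about $m_0$, it suffices to show that $2A>m_0(-\nu)$. The point $\zeta=-\alpha$ corresponds to $\omega=\delta<\frac12$. Twice the factor $n=0$ at that point equals
$$\frac{(1-2\alpha)(1+\alpha)^2}{(1-\alpha)^3}=1+\frac{3\alpha-6\alpha^2-\alpha^3}{(1-\alpha)^3}\ge1+\frac{8\alpha}9 .$$
The logarithm of the product of the other factors is
$$-\sum_{n\ge1}\int_{x_n}^{x_n+\alpha}\frac{2\delta^2\,dx}{x(x^2-\delta^2)}\ge-\frac\alpha{15}\sum_{n\ge1}n^{-3}\ge-\frac\alpha{10}.$$
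Hence $2A/m_0(-\nu)\ge(1+\frac{8\alpha}9)(1-\frac\alpha{10})>1$.

Finally, Stirling's formula gives $m_j=(-\omega^2)^{\alpha/2}(1+O(|\omega|^{-2}))$ in sectors around the imaginary axis. The first-order corrections cancel by evenness. Together with Cauchy's estimates, this proves (3). ∎

## Appendix B. Transport–dispersion operators

**Lemma B.1.** *Let $\mathcal P=c+B\partial_y-|D|^\alpha\partial_y$, with $B$ and $c$ real.*

1. *If $B$ is Lipschitz, $c$ is bounded and $v,\mathcal Pv\in L^2$, then $\langle\mathcal Pv,v\rangle=\int(c-B'/2)v^2$.*

*Assume further that $B'-1\in H^1$ and $c-c_\infty\in H^1$ for a constant $c_\infty>\frac12$.*

2. *$\mathcal P$ is Fredholm of index zero from $\mathcal D=\{v\in H^1:\mathcal Pv\in H^1\}$, with the graph norm, to $H^1$.*
3. *If $v\in L^2$ and $\mathcal Pv\in H^1$, then $v\in H^1$.*

*Proof.* (1) Let $v_\epsilon$ be a mollification of $v$. Since $B$ is Lipschitz, Friedrichs' commutator lemma gives $\mathcal Pv_\epsilon\to\mathcal Pv$ in $L^2$. The operator $|D|^\alpha\partial_y$ is skew-adjoint. The transport term is integrated by parts with a cutoff at infinity, using $B=O(\langle y\rangle)$. Let $\epsilon\to0$.

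(2), (3) We first record a local estimate. If $v\in L^2$ and $\mathcal Pv\in H^1$, then
$$|D|^\alpha v=Bv+\int_0^y\big((c-B')v-\mathcal Pv\big)+\text{const}.$$
Iterating (1.3) bounds $v$ in $H^{1+\alpha}_{\rm loc}$ by $\|v\|_{L^2}+\|\mathcal Pv\|_{H^1}$.

Choose $\chi\in C_c^\infty$ with $c+\chi-|B'|/2\ge c_*>0$. By (1), $\mathcal P+\chi$ is injective on $L^2$. We claim that it maps $\mathcal D$ onto $H^1$.

Let $F\in H^1$, and let $\mathcal P_n$ be $\mathcal P+\chi$ with $B$ replaced by $B_n=\max(-n,\min(B,n))$. Then $|B_n'|\le|B'|$. The operator $\mathcal P_n$ is coercive, and is a lower-order perturbation of $-|D|^\alpha\partial_y$. So it is a bijection from $H^{1+\alpha}$ to $L^2$. By elliptic regularity, the solution of $\mathcal P_nv_n=F$ belongs to $H^{2+\alpha}$. Applying (1) to the equation and to its derivative, we get
$$c_*\|v_n\|_{L^2}\le\|F\|_{L^2},\qquad c_*\|v_n'\|_{L^2}\le\|F'\|_{L^2}+\|(c+\chi)'\|_{L^2}\|v_n\|_{L^\infty}.$$
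Since $\|v_n\|_{L^\infty}^2\le\|v_n\|_{L^2}\|v_n'\|_{L^2}$, the sequence is bounded in $H^1$. A weak limit proves the claim.

By the local estimate, multiplication by $\chi$ is compact from $\mathcal D$ to $H^1$. This gives (2). Under the hypotheses of (3), the local estimate gives $(\mathcal P+\chi)v\in H^1$. The claim and injectivity on $L^2$ then give $v\in H^1$. ∎
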